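\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\bb}{\mathbf b}
\newcommand{\bx}{\mathbf x}

\begin{document}

\title{Exact generation of Weil--Petersson random surfaces:\\
a fast recursive method and Zograf's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The Weil--Petersson measure is the standard model of a random hyperbolic
surface of large genus $g$. Mirzakhani's recursion allows one in principle to
sample it by the recursive method, but only after tabulating
$e^{\Theta(\sqrt g)}$ intersection numbers.

We replace this table by an upper bound built on a single saddle-point
integral, which is evaluated only to the precision that each random choice
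requires. This gives an exact generator. Its average cost is $O(g\log^3 g)$
arithmetic operations for a fixed positive number of cusps, and polynomial in
$g$ for closed surfaces. We know of no earlier polynomial-time generator, even
an approximate one.

The same bound determines the constant in the large-genus asymptotics of
Weil--Petersson volumes, due to Mirzakhani and Zograf. It equals
$1/\sqrt\pi$, as conjectured by Zograf.
\end{abstract}

\noindent{\it Keywords:} Random generation, Recursive method, Random
hyperbolic surfaces, Weil--Petersson volumes.

\section{Introduction}

Our subject is the exact sampling of hyperbolic surfaces of genus $g$ with $n$
cusps, from the Weil--Petersson probability measure on their moduli space
$\cM_{g,n}$. The geometry of these surfaces for large $g$ has been studied
intensively since the work of Mirzakhani \cite{Mir13}. The definition of the
model, however, gives no way of drawing one of them.

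Two strategies come to mind. The first is rejection. The measure is the
Lebesgue measure in Fenchel--Nielsen coordinates \cite{Wol}, so one could draw
these coordinates in a large box and correct for the number of times that each
surface is represented. We know of no subexponential bound for this procedure.
The second is the recursive method \cite{FZV}, since the volumes satisfy a
recursion with positive terms \cite{Mir07}. But they are polynomials whose
coefficients are indexed by integer partitions, and the table has
$e^{\Theta(\sqrt g)}$ entries.

Explicit constructions exist in special situations. In genus zero the measure
has an encoding by labelled trees \cite{BC}. In large genus the Brooks--Makover
surfaces \cite{BM} are easy to draw, but they follow a different, discrete law.
To our knowledge, no generator for the Weil--Petersson measure with cost
polynomial in $g$ was known, whether exact or approximate.

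Our starting point is an idea of Bassino and Sportiello \cite{BS}. The
recursive method does not need its table. It needs certified estimates of the
branching probabilities, which saddle-point integrals can supply, and these have
to be refined only when a random number falls close to a threshold. We have no
such integral for the coefficients of the volumes. We therefore construct an
upper bound that has one, that is compatible with the recursion, and that loses
only a constant factor over the whole run. We obtain:
\begin{itemize}
\item[(1)] for each fixed $n\ge1$, an exact generator on $\cM_{g,n}$ with
average cost $O(g\log^3g)$ (Theorem \ref{th.cusps});
\item[(2)] an exact generator for closed surfaces, with average cost
$g^{O(1)}$ (Theorem \ref{th.closed});
\item[(3)] the value of the constant $C_{\rm MZ}$ in the formula of Mirzakhani
and Zograf \cite{MZ} for the total volume,
\begin{equation}\label{eq.MZ}
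V_{g,n}\sim C_{\rm MZ}\,\frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt g}
\qquad(n\ge0\text{ fixed},\ g\to\infty).
\end{equation}
They proved that this holds with a constant $0<C_{\rm MZ}<\infty$ independent
of $n$. Zograf \cite{Zog} conjectured that $C_{\rm MZ}=1/\sqrt\pi$, and we know
of no earlier proof (Theorem \ref{th.const}).
\end{itemize}
The generators output a pants decomposition with its lengths and twists. As
these are real numbers, we count operations in the usual model of \cite{Dev}.
Arithmetic, comparisons, elementary functions and uniform variates have unit
cost.\footnote{We make no claim on bit complexity. The letters $C$ and $\eta$
denote large and small positive absolute constants, which may change from line
to line. The algorithms use some of them.}

Several other ingredients have precedents. Rejection against a recursive upper
bound was used for permanents by Huber \cite{Hub}. The argument of Section
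\ref{sec.paths} is an intertwining in the sense of \cite{RP}. Integrals of
powers of the function $I$ of Section \ref{sec.solv} appear in the physics
literature, where they lead non-rigorously to Zograf's formula
\cite{SSS,EGGLS}. The random walk on the number of boundaries in Appendix
\ref{app.const} follows Aggarwal \cite{Agg}.

\section{Two examples}

We measure geodesics by their \emph{half-lengths}, and regard a cusp as a
boundary of half-length $0$. Surfaces are counted with weight
$1/|\mathrm{Aut}|$. Let $\xi,\upsilon,\epsilon$ be independent, with
$\PP(\xi>r)=1/(1+e^r)$, with $\upsilon$ uniform on $[-1,1]$, and with $\epsilon$
a fair sign. Set
\[
Y_x=x\upsilon+\xi,\qquad Y_{x,x'}=x\upsilon+x'\epsilon+\xi .
\]
In this notation Mirzakhani's identity \cite{Mir07} reads as follows. Take a
connected surface other than a pair of pants, and a boundary of half-length
$x$. Give a weight to each pair of pants adjacent to this boundary. The weight
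is $2\PP(Y_x>u+v)$ if its other two ends are interior geodesics of half-lengths
$u,v$, which may coincide. It is $2\PP(Y_{x,x'}>u)$ if they are a boundary of
half-length $x'$ and an interior geodesic of half-length $u$. Then the weights
sum to $1$.\footnote{They are her $\mathcal D(2x,2u,2v)/2x$ and
$\mathcal R(2x,2x',2u)/2x$, as one sees by differentiating $\mathcal D$ and
$\mathcal R$ in the first argument. For cusps see also \cite{TWZ}.}

Our first example, the one-holed torus, presents no difficulty. Multiply the
measure by the identity and unfold the sum over pairs of pants. By Wolpert's
formula, the result is the measure $4u\,\PP(Y_x>2u)\,du$ on the half-length of
an interior geodesic, together with a uniform twist. Its mass is
$(x^2+\pi^2)/12$, and a torus is sampled by drawing two real numbers.

The second example is the general surface, and it is convenient to drop
connectivity. Let $\cM_\chi(\bx)$ be the moduli space of surfaces of area
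$2\pi\chi$, with $n$ labelled boundaries of half-lengths
$\bx=(x_1,\dots,x_n)$, in which every component has a boundary. The empty
surface has mass $1$. Fix a boundary $i$. The unfolding by which Mirzakhani
proves her recursion applies to any test function. It shows that the measure on
$\cM_\chi(\bx)$ is the sum of the following terms:
\begin{equation}\label{eq.geom}
\begin{array}{lll}
\text{split:}& x_i\to(u,v), & 16\,uv\,\PP(Y_{x_i}>u+v)\,du\,dv;\\
\text{merge with }i':& (x_i,x_{i'})\to u, & 8\,u\,\PP(Y_{x_i,x_{i'}}>u)\,du;\\
\text{torus:}& x_i\to\emptyset, & 4\,u\,\PP(Y_{x_i}>2u)\,du;\\
\text{pants with }\{i',i''\}:& (x_i,x_{i'},x_{i''})\to\emptyset, & 1.
\end{array}
\end{equation}
In each term the rest of the surface follows the Weil--Petersson measure on
$\cM_{\chi-1}$, with the modified list of boundaries, and all new twists are
uniform. The last two terms describe the case in which the component of $i$ is
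a one-holed torus or a pair of pants.

These kernels preserve polynomials. For odd $b\ge1$ put $p_b(x)=x^{b-1}/b!$,
and define $a_j$ by
\[
\EE e^{t\xi}=\frac{\pi t}{\sin\pi t}=2\sum_{j\ge0}a_jt^{2j}.
\]
Thus $a_0=\frac12$, and $a_j=\sum_{k\ge1}(-1)^{k-1}k^{-2j}\in[\frac12,1)$ for
$j\ge1$. We also have $\EE e^{tx\upsilon}=\sum_bp_b(x)t^{b-1}$ and
$\EE e^{tx'\epsilon}=\sum_b b\,p_b(x')t^{b-1}$. The left sides below are
multiples of even moments of the symmetric variables $Y$, so for odd $c,c'$
\begin{equation}\label{eq.poly}
\begin{aligned}
16\iint uv\,\PP(Y_x>u+v)\,p_c(u)p_{c'}(v)\,du\,dv
 &=\sum_{b+2j-3=c+c'}16a_j\,p_b(x),\\
8\int u\,\PP(Y_{x,x'}>u)\,p_c(u)\,du
 &=\sum_{b+b'+2j-3=c}8a_jb'\,p_b(x)p_{b'}(x'),\\
4\int u\,\PP(Y_x>2u)\,du&=\sum_{b+2j-3=0}a_j\,p_b(x).
\end{aligned}
\end{equation}

This gives a discrete problem. A \emph{state} is a pair $\sigma=(\chi,\bb)$,
where $\bb$ is a list of $n\ge1$ odd positive \emph{labels}, such that
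\[
s=\sum_i b_i,\qquad m=\frac{3\chi-s}{2}\in\{0,1,2,\dots\}.
\]
We add the final state $(0,\emptyset)$. A \emph{move} $M$ of \emph{index}
$j\ge0$ chooses a boundary $i$, lowers $\chi$ by one, and does one of the
following:
\begin{itemize}
\item split $b_i$ into an ordered pair of labels with sum $b_i+2j-3$
\hfill($16a_j$);
\item merge $b_i$ and another label $b_{i'}$ into $b_i+b_{i'}+2j-3$
\hfill($8a_jb_{i'}$);
\item delete $b_i$, if $b_i=3-2j$ (torus) \hfill($a_j$);
\item delete $b_i$ and two other labels, if all three are $1$ and $j=0$ (pants)
\hfill($1$).
\end{itemize}
Its weight $\omega(M)$ is $1/n$ times the number in parentheses. Moves that do
not lead to a state are discarded. Every move changes $s$ into
$s_j=s+2j-3$, and $m$ into $m-j$. The weight of a path is the product of the
weights of its moves, and $W(\sigma)$ is the total weight of the paths from
$\sigma$ to the final state.

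The numbers $W(\sigma)$ form the table that we cannot afford. Three tasks lie
ahead:
\begin{itemize}
\item[i)] to turn a random path into a random surface;
\item[ii)] to replace $W$ by an explicit upper bound, without losing a constant
factor at each of the $\chi$ steps;
\item[iii)] to perform each step in polylogarithmic time, and exactly.
\end{itemize}

\section{Quasi-linear recursive method with oracles}

In this section we carry out the three tasks, assuming an oracle for two
families of coefficients. The oracle is built in Section \ref{sec.oracle}.

\subsection{From paths to surfaces}\label{sec.paths}

Fix $\chi$ and $\bx$. Give to a path from $(\chi,\bb)$ to the final state its
weight times $\prod_ip_{b_i}(x_i)$, and let $\bb$ vary. We \emph{realise} the
path by following its moves in order. At each move we draw the new half-lengths
with density proportional to the corresponding integrand of \eqref{eq.poly},
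where $c,c'$ are the new labels. We glue with independent uniform twists.

We identify the resulting measure by induction on $\chi$. Fix the type of the
first move, the boundaries that it involves, and the new list of labels
$\bb'$. The rest of the construction depends on $\bb$ only through $\bb'$. We
can therefore sum over $j$ and over the old labels of the boundaries involved.
This produces $1/n$ times the right side of \eqref{eq.poly}, which is precisely
the normalising constant of the density just used. For a pants move it produces
$1/n$.

After the first move, the new list of half-lengths $\bx'$ and the labels $\bb'$
thus carry $1/n$ times the kernel in \eqref{eq.geom}, times
$\prod_k p_{b'_k}(x'_k)$. By induction the remaining moves, summed over $\bb'$,
produce the Weil--Petersson measure on $\cM_{\chi-1}(\bx')$. Summing over the
types and over the $n$ choices of $i$ proves the following.

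\begin{proposition}\label{pr.paths}
The realisation of the weighted paths is the Weil--Petersson measure on
$\cM_\chi(\bx)$. In particular, its mass is
$\sum_\bb W(\chi,\bb)\prod_ip_{b_i}(x_i)$.
\end{proposition}

So the whole path can be drawn before any length. Appendix \ref{app.lengths}
shows that the lengths then cost $O(\chi\log\chi)$ on average.

\subsection{A solvable recursion}\label{sec.solv}

Let $n_1$ and $n_3$ be the numbers of labels equal to $1$ and to $3$. Fix $i$
and $j\le m$, and omit the factor $1/n$. The merges at $i$ weigh
$8a_j(s-b_i)$ in total, and the splits weigh $8a_j(b_i+2j-3)$. The sum is
$8a_js_j$, which depends on the labels only through $s$. There is one exception:
if $b_i=1$ and $j=0$, the sum is $8a_0(s-n_1)$.

We therefore look for a solution of
\begin{equation}\label{eq.rec}
\Phi_\chi(m)=\sum_{j=0}^m8a_js_j\,\Phi_{\chi-1}(m-j)\qquad(\chi\ge2).
\end{equation}
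Put
\[
I(t)=\frac{\sin\pi t-\pi t\cos\pi t}{4\pi^3},\qquad\text{so that}\qquad
\frac1{tI'(t)}=8t^{-3}\sum_ja_jt^{2j}.
\]
For the series $F_\chi=\sum_m\Phi_\chi(m)t^{2m-3\chi}$, equation \eqref{eq.rec}
says that $F_\chi=-F_{\chi-1}'/I'$. It is solved by
$F_\chi=\Gamma(\chi)I^{-\chi}$, that is, by
\begin{equation}\label{eq.Phi}
\Phi_\chi(m)=\Gamma(\chi)(4\pi^2)^\chi Q_\chi(m),\qquad
Q_\tau(m)=\oint\frac{dz}{2\pi i}\,\frac{P(z)^\tau}{z^{m+1}},
\end{equation}
where $P(z)=z^{3/2}/(4\pi^2I(\sqrt z))$. We write $\Phi(\sigma)=\Phi_\chi(m)$.

The product formula for the Bessel function $J_{3/2}$ gives
$I(t)=\frac{t^3}{12}\prod_k(1-t^2/r_k^2)$, with real $r_k\asymp k$. We have
$r_k>1$, since $I$ increases on $[0,1]$. Moreover $I(1)=1/4\pi^2$, $I'(1)=0$ and
$I''(1)=-1/4$. Hence $P$ is the generating function of a sum of independent
geometric variables, with mean $3/2$ and variance $\pi^2/4$.

For real $\tau\ge1$, the sequence $Q_\tau$ is therefore positive and
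log-concave. The local limit theorem gives
\begin{equation}\label{eq.llt}
\max_mQ_\tau(m)\le C\tau^{-1/2},\qquad
Q_\tau(m)\sim(\pi^3\tau/2)^{-1/2}\quad\text{for }|m-3\tau/2|\le1 .
\end{equation}
It follows that, for $0\le m'\le m\le3\tau/2+1$,
\begin{equation}\label{eq.mono}
Q_\tau(m')\le CQ_\tau(m),\qquad
\sum_{k\le m}Q_\tau(k)\le C\sqrt\tau\,Q_\tau(m).
\end{equation}
The first bound holds by unimodality and \eqref{eq.llt}. For the second, the
ratio of the sum to $Q_\tau(m)$ increases with $m$ by log-concavity, and we
evaluate it at $m=\lfloor3\tau/2\rfloor+1$.

At a state with $\chi\ge2$, set $\kappa_j=8a_j\Phi_{\chi-1}(m-j)/\Phi_\chi(m)$,
with $\kappa_j=0$ for $j>m$. Then
\begin{equation}\label{eq.kappa}
\sum_j\kappa_js_j=1,\qquad\kappa_0,\kappa_1\le\frac C\chi,\qquad
\sum_j\kappa_j\le C\min\Big(\frac1{\sqrt\chi},\frac1n\Big).
\end{equation}
The identity is \eqref{eq.rec}. The bounds on $\kappa_0$ and $\kappa_1$ come
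from $Q_\chi(m)\ge Q_1(j)Q_{\chi-1}(m-j)$. The bound $C/\sqrt\chi$ then comes
from \eqref{eq.mono}, since $m\le3(\chi-1)/2+1$. Finally, if $s\ge6$ then all
$s_j\ge s/2$, so that $\sum_j\kappa_j\le2/s\le2/n$. If $s<6$ then $n\le5$, and
the bound $C/n$ follows from the previous one.

\subsection{An upper bound compatible with the recursion}\label{sec.upper}

Only the labels $1$ and $3$ prevent $\Phi$ from satisfying the recursion of $W$.
We now show that they are created rarely and removed quickly.

Let $\chi\ge2$. Give to a move $M:\sigma\to\sigma'$ the \emph{mass}
$k(M)=\omega(M)\Phi(\sigma')/\Phi(\sigma)$, and let
$KF(\sigma)=\sum_Mk(M)F(\sigma')$. Write $K=\frac1n\sum_iK_i$, where $K_i$
collects the moves at $i$, with their masses multiplied by $n$. Put
\[
\nu=n_1+n_3,\qquad y=2n_1+n_3,\qquad\text{so that}\qquad
y/2\le\nu\le n\le3\chi .
\]
Call a split \emph{bad} if one of its parts is at most $3$. In $K_i$ we have
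the following, by \eqref{eq.kappa}.
\begin{itemize}
\item[(a)] The merges and splits have total mass $1$ if $b_i\ge3$, and
$1+\kappa_0(3-n_1)$ if $b_i=1$.
\item[(b)] There are at most four bad splits of index $j$, each of mass
$2\kappa_j$. So the bad splits have mass at most
$\beta=C\min(\chi^{-1/2},n^{-1})$. They increase $y$ by at most $4$.
\item[(c)] The other splits and the merges never increase $y$, and they
decrease it if $b_i\le3$. Indeed, a merge can produce a label at most $3$ only
from the pairs $\{1,1\}$, $\{1,3\}$, $\{3,3\}$ and $\{1,5\}$, and in the last
two cases that label is $3$.
\item[(d)] Torus and pants moves require $b_i\le3$. The former has mass at most
$C/\chi$ and decreases $y$. The latter have total mass at most $Cy^2/\chi$ and
decrease $y$ by $6$.
\end{itemize}
By (a) and (d), there is a constant $C_0$ such that
\[
|K1-1|\le D,\qquad\text{where}\qquad D(\sigma)=C_0\,\frac\nu n\,\frac{y^2}\chi .
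\]

Let $A\ge2$. Define $h(y)=A^y(y!)^{1/5}$ for $y\ge1$, and $h(y)=0$ for $y\le0$.
We also regard $h$ as a function of the state. If $b_i\ge5$, then
$K_ih\le h(y)+\beta h(y+4)$. If $b_i\le3$, then
\[
C_0y^2+K_ih\le C_0y^2+Ch(y-1)+\frac{Cy^2}\chi h(y-6)+\beta h(y+4).
\]
Here $y^2\le Ch(y)/A$ and $h(y-1)\le h(y)/A$. Also
$h(y-6)\le Cy^{-6/5}h(y)/A$ and $y\le6\chi$. The first three terms on the right
thus add up to at most $Ch(y)/A$, and we fix $A$ so that this is at most
$h(y)/2$. Averaging over $i$ gives
\[
\chi D+Kh\le\Big(1-\frac y{4n}\Big)h(y)+\beta h(y+4).
\]
Set $H(\sigma)=h(y)/\chi$, so that $KH=Kh/(\chi-1)$. Then
\[
D+KH-H\le\frac1{\chi-1}
\Big[\Big(\frac1\chi-\frac y{4n}\Big)h(y)+\beta h(y+4)\Big].
\]
For $y\ge1$ the bracket is at most
$\frac{h(y)}n\big(3-\frac y4+CA^4(y+4)^{4/5}\big)$. This is negative when $y$
exceeds a constant $y_0$. For $y\le y_0$ the bracket is $O(\chi^{-1/2})$. Hence
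there is a constant $B$ such that
\begin{equation}\label{eq.lyap}
D+KH\le H+B\chi^{-3/2}.
\end{equation}
In particular $K(1+H)\le(1+B\chi^{-3/2})(1+H)$. Define
\[
U(\sigma)=\gamma_\chi\,\Phi(\sigma)\,(1+H(\sigma)),\qquad
\gamma_\chi=\gamma_1\prod_{k=2}^\chi(1+Bk^{-3/2}).
\]
We take $U=1$ at the final state, and choose $\gamma_1$ so that $U\ge W$ at the
three states with $\chi=1$. The sequence $\gamma_\chi$ is bounded, and we have
proved the following.

\begin{proposition}\label{pr.upper}
At every state other than the final one,
$\sum_M\omega(M)U(\sigma')\le U(\sigma)$. Consequently
$W\le U\le C\,\Phi\cdot(1+H)$.
\end{proposition}

\subsection{The cost of a step}

A \emph{trial} from $\sigma_0$ proceeds as follows. At the state $\sigma$, it
performs the move $M$ with probability $\omega(M)U(\sigma')/U(\sigma)$, and it
aborts with the remaining probability. These ratios telescope. Each complete
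path is therefore produced with probability equal to its weight divided by
$U(\sigma_0)$.

Let $a(z)=\sum_ja_jz^j$ and $Q^+_\chi(m)=[z^m]\,a(z)P(z)^\chi$. Assume that an
oracle returns $Q_\chi(m)$ and $Q_\chi^+(m)$, for $m\le3\chi/2+1$, with relative
error $\delta$ and at cost $O(\log^{3/2}(\chi/\delta))$. We use it as in
\cite{BS}. To compare a uniform variate with a threshold, we compute the
threshold within $2^{-k}$ for $k=1,2,\dots$, until the answer is certain. Level
$k$ is reached with probability $O(2^{-k})$. The comparison is exact, and it
costs $O(\log^{3/2}\chi)$ on average.

The step at $\chi=1$ is explicit, so let $\chi\ge2$. A move that changes $y$
into $y'$ has probability $k(M)w(y')$, where
\[
w(y')=\frac{\gamma_{\chi-1}\,(1+h(y')/(\chi-1))}{\gamma_\chi\,(1+h(y)/\chi)} .
\]
The function $w$ is increasing, and $w(y+4)\le\chi^{O(1)}$. The values of $h$
and $\gamma$ are tabulated in linear time. Let $T_j$ be the total probability
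of the moves of index $j$.

\emph{The move, given its index.} Store the labels in a balanced binary tree.
Each node records how many labels below it equal $1,3,5,7,9$, as well as the
number and the sum of the larger ones. For a given $j$, group the moves by their
type, by the values $\min(b,11)$ of the old labels involved, and by the new
labels that are at most $3$. There are $O(1)$ groups, and $y'$ is constant in
each. Their weights can be read from the root, so $T_j/\kappa_j$ is computed in
constant time. Within a group, the boundaries are chosen uniformly or with
weights affine in their labels, which takes $O(\log\chi)$ operations.

\emph{Small index, large index, or abortion.} Let $f_i$ be the contribution of
$b_i$ to $y$. For $j\ge5$ we have $T_j=\kappa_jt(j)$, where $t(j)$ is the
average over $i$ of
\[
\sum_{i'\ne i}b_{i'}w(y-f_i-f_{i'})+(b_i+2j-11)\,w(y-f_i)
+4w(y-f_i+1)+4w(y-f_i+2).
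\]
So $t(j)$ is an affine function of $s_j$, with coefficients of size
$\chi^{O(1)}$. Now $\sum_j\kappa_js_j=1$, and
\[
\sum_j\kappa_j=\frac{2\,Q^+_{\chi-1}(m)}{\pi^2(\chi-1)\,Q_\chi(m)} .
\]
Hence $O(1)$ calls to the oracle give $T_0,\dots,T_4$ and $\sum_{j\ge5}T_j$ to
any absolute precision. One uniform variate decides between these six cases and
abortion.

\emph{A large index.} It remains to draw $j\in[5,m]$ with probability
proportional to $a_jt(j)Q_{\chi-1}(m-j)$. If $2\alpha$ is the slope of $t(j)$ in
$j$, the formula above gives $t(5)\ge8\alpha$. Therefore $t(2j)\le3t(j)$.

Cut $[5,m]$ into the blocks $[5\cdot2^k,5\cdot2^{k+1})$. By \eqref{eq.mono}, the
weights in a block are at most $C$ times the weight at its left end. That weight
is in turn at most $C$ times each weight of the preceding block. Estimating the
$O(\log\chi)$ left ends within a factor $2$ thus gives an envelope, constant on
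each block, whose mass exceeds the true mass by a bounded factor. We draw $j$ by
rejection from this envelope.\footnote{The acceptance test also needs $a_j$.
For $j\ge5$ its alternating series gives precision $2^{-k}$ with $O(2^{k/10})$
terms, so the average cost is $O(1)$.}

Adding these costs, we obtain the following.

\begin{proposition}\label{pr.trial}
Given the oracle, a trial from $\sigma_0=(\chi,\bb)$ has average cost
$O(\chi\log^3\chi)$. It produces each path to the final state with probability
equal to its weight divided by $U(\sigma_0)$.
\end{proposition}

\section{Construction of the oracles}\label{sec.oracle}

We have to estimate the coefficient of $z^m$ in $G=P^\chi$ or $G=aP^\chi$. Both
functions are elementary, since $a(z)=\pi\sqrt z/(2\sin\pi\sqrt z)$. The case
$m=0$ is explicit, so let $1\le m\le3\chi/2+1$.

\subsection{Locating the saddle point}

For $0<z<1$, let $S$ and $J$ be independent, with generating functions
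$\zeta\mapsto(P(z\zeta)/P(z))^\chi$ and $\zeta\mapsto a(z\zeta)/a(z)$. Let $Z=S$
or $Z=S+J$, according to the choice of $G$. The required coefficient is
$G(z)z^{-m}\PP(Z=m)$.

The variable $S$ is a sum of geometric variables, with parameters $z/r_k^2$
bounded away from $1$. Its first three cumulants are of order $\chi z$. Its mean
$\chi zP'(z)/P(z)$ is increasing in $z$, has derivative $O(\chi)$, and equals
$3\chi/2$ at $z=1$.

Put $z_0=1-1/(2\sqrt\chi)$, which keeps us away from the pole of $a$. If the mean
at $z_0$ is less than $m$, take $z=z_0$. Otherwise $O(\log\chi)$ bisections
give a $z\le z_0$ with $|\EE S-m|\le\frac12$. In both cases
\[
\chi z\asymp m,\qquad|\EE S-m|\le C\sqrt m,\qquad1-z\ge\eta/\sqrt m .
\]

\subsection{Three bounds}

The geometric variables of parameter $z/r_1^2$ alone give
\begin{equation}\label{eq.b1}
|\EE e^{i\theta Z}|\le|\EE e^{i\theta S}|\le e^{-\eta m\theta^2}
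\qquad(|\theta|\le\pi).
\end{equation}
Together with the bounds on the cumulants, this yields the local limit theorem
for $S$. Thus $\PP(S=m)\ge\eta/\sqrt m$ for large $m$. The same holds for
bounded $m$, because $S$ is then compound Poisson with bounded total rate, and
with a rate of unit jumps bounded below. Since $a(z)\asymp1/(1-z)$, we also have
$\PP(J=0)\ge\eta/\sqrt\chi$. Hence
\begin{equation}\label{eq.b2}
\PP(Z=m)\ge\eta/\chi .
\end{equation}
Finally, for $t=\pm\eta/\sqrt m$ with $\eta$ small, both $\EE e^{t(S-m)}$ and
$\EE e^{tJ}$ are bounded. Therefore
\begin{equation}\label{eq.b3}
\PP(|Z-m|\ge N)\le Ce^{-\eta N/\sqrt m}.
\end{equation}

\subsection{Quadrature near the saddle point}

Let $\theta_k=2\pi k/N$, where $k$ runs over the $N$ integers with
$-\pi<\theta_k\le\pi$. Then
\[
\frac1N\sum_k\frac{G(ze^{i\theta_k})}{G(z)}\,e^{-im\theta_k}
=\sum_{l\in\mathbb Z}\PP(Z=m+lN).
\]
Put $\ell=\log(\chi/\delta)$, with $\delta<\frac12$, and take
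$N=\lceil C\ell\sqrt m\rceil$. By \eqref{eq.b3}, the terms with $l\ne0$
contribute at most $\eta\delta/2\chi$, where $\eta$ is the constant of
\eqref{eq.b2}. By \eqref{eq.b1}, so do the nodes with
$|\theta_k|>C\sqrt{\ell/m}$. Only $O(\ell^{3/2})$ nodes remain, and \eqref{eq.b2}
converts the absolute error into a relative one.

\begin{proposition}\label{pr.oracle}
For $0\le m\le3\chi/2+1$, the numbers $Q_\chi(m)$ and $Q^+_\chi(m)$ can be
computed with relative error at most $\delta$ in $O(\log^{3/2}(\chi/\delta))$
operations.
\end{proposition}

\section{Summary of the two generators}

Consider first $n\ge1$ cusps, with $n$ fixed, and put $\chi=2g-2+n$. At $\bx=0$,
only the labels $\bb=(1,\dots,1)$ contribute in Proposition \ref{pr.paths}. The
algorithm is the following.
\begin{itemize}
\item[1)] Run trials from $\sigma_0=(\chi,(1,\dots,1))$, until one produces a
complete path that describes a connected surface.
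\item[2)] Realise this path.
\end{itemize}
By Propositions \ref{pr.paths} and \ref{pr.trial}, the output has the required
law, and a trial succeeds with probability $V_{g,n}/U(\sigma_0)$. Proposition
\ref{pr.upper} and \eqref{eq.llt} give
$U(\sigma_0)=O_n(\Gamma(\chi)(4\pi^2)^\chi\chi^{-1/2})$. By \eqref{eq.MZ}, the
probability of success is bounded below.

\begin{theorem}\label{th.cusps}
For each fixed $n\ge1$, this algorithm samples exactly the Weil--Petersson
probability measure on $\cM_{g,n}$, with average cost $O(g\log^3g)$.
\end{theorem}

A closed surface has no boundary to start from, so we cut it along its shortest
closed geodesic. This geodesic is simple, and its half-length is at most
$x_g=\log(4g-2)$ \cite[Chap.~5]{Bus}. It is almost surely unique, because
distinct simple curves have distinct analytic length functions.

Let $\chi=2g-2$, with $g\ge2$. Take $x\in[0,x_g]$ with the measure $2x\,dx$ and
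a surface in $\cM_\chi(x,x)$, and glue the two boundaries with a uniform twist.
By unfolding, the restriction of this measure to the event that the glued curve
is the shortest is the Weil--Petersson measure on $\cM_{g,0}$. Separating curves
are included, since we allow disconnected surfaces. We therefore repeat the
following round until it succeeds.
\begin{itemize}
\item[1)] Draw $(x,b_1,b_2)$ with weight
$2x\,p_{b_1}(x)p_{b_2}(x)\,U(\chi,(b_1,b_2))$, for $0\le x\le x_g$.
\item[2)] Run one trial from $(\chi,(b_1,b_2))$. If it does not abort, realise
its path and glue the two boundaries.
\item[3)] Accept if no closed geodesic is shorter than $2x$.
\end{itemize}
In step 1 there are $O(g^2)$ pairs of labels. Their weights are computed exactly
in polynomial time, by expanding $P^\chi$. Given the labels, $x$ has density
proportional to $x^{b_1+b_2-1}$.

By Propositions \ref{pr.paths} and \ref{pr.trial}, a round succeeds with
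probability $V_{g,0}/\mathcal Z$, where $\mathcal Z$ is the total weight in step
1, and the accepted surface has the required law. Since
$\sum_bp_b(x)=\sinh(x)/x$,
\[
\mathcal Z\le C\,\frac{\Gamma(\chi)(4\pi^2)^\chi}{\sqrt\chi}
\int_0^{x_g}\frac{\sinh^2x}x\,dx\le Cg^2\,V_{g,0},
\]
again by \eqref{eq.MZ}. So $O(g^2)$ rounds suffice on average. Appendix
\ref{app.systole} performs step 3 at average cost $g^{O(1)}$.

\begin{theorem}\label{th.closed}
This algorithm samples exactly the Weil--Petersson probability measure on the
moduli space of closed surfaces of genus $g$, with average cost $g^{O(1)}$.
\end{theorem}

We have not optimised the exponent. We do not know whether closed surfaces can
also be generated in quasi-linear time.

\appendix

\section{Drawing the lengths}\label{app.lengths}

The three laws in \eqref{eq.poly} reduce to a density on $r>0$ proportional to
\[
e^{\varphi(r)}=r^d\,\PP(Y_x>r-x'),\qquad d\ge1 .
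\]
For a torus, take $r=2u$, $d=1$ and $x'=0$. For a split, take $r=u+v$,
$d=c+c'+1$ and $x'=0$. The ratio $u/r$ is then an independent
Beta$(c+1,c'+1)$ variable, which has constant average cost \cite{Dev}. For a
merge, use
\[
2\PP(Y_{x,x'}>u)=\PP(Y_x>u-x')+\PP(Y_x>u+x').
\]
The second term is at most the first. We take $r=u$ and $d=c$, and correct by a
rejection that accepts with probability at least $\frac12$.

The function $\varphi$ is elementary. It is concave, because $Y_x$ has a
log-concave density. Let $F(r)=1/(1+e^r)$. We have $|F'|,|F''|\le F$, and
$-F'\ge F/2$ on $r\ge0$. Since $\PP(Y_x>r)=\EE F(r-x\upsilon)$, it follows that:
\begin{itemize}
\item the mode of $\varphi$ lies in $[d,\,x+x'+2d]$;
\item $|\varphi''|\le6$ on $r\ge d/2$;
\item $\varphi'\le-\frac14$ on $r\ge x+x'+4d$.
\end{itemize}
Bisection gives a point $\hat r\ge d$ within $\frac12$ of the mode, and then
$\varphi(\hat r)\ge\max\varphi-1$. Doubling gives the least
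$d_\pm\in\{1,2,4,\dots\}$ such that
$\varphi(\hat r\pm d_\pm)\le\varphi(\hat r)-1$, where $\varphi=-\infty$ on
$r\le0$. By concavity, $e^\varphi$ is bounded on the two sides of $\hat r$ by
$\exp(\varphi(\hat r)+2-|r-\hat r|/d_\pm)$.

This envelope has mass $O(e^{\varphi(\hat r)}(d_++d_-))$. The true mass is of
the same order, since $\varphi\ge\varphi(\hat r)-C$ on an interval of length
$\frac12\max(d_+,d_-)$. Rejection thus produces $r$ at average cost
$O(\log(2+x+x'+d))$.

Finally, $d=O(\chi)$, and $r$ has an exponential tail beyond $x+x'+4d$. Each
move thus increases the sum of the current half-lengths by $O(\chi)$, plus a
variable with an exponential tail. Condition on the path and on the initial
half-lengths, which are $O(\log\chi)$ in our applications. Then the largest
half-length has $k$-th moment $O_k(\chi^{2k})$. By Jensen's inequality, the
whole realisation costs $O(\chi\log\chi)$ on average.

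\section{A test for the shortest geodesic}\label{app.systole}

We are given a closed surface in Fenchel--Nielsen coordinates, with all pants
curves of length at most $\Lambda$, where $\Lambda\ge1$. We must decide whether
some closed geodesic is shorter than $\lambda=2x$. Put
$\lambda_1=\min(\lambda,1)$ and $R=\lambda+2$, so that $e^R=O(g^2)$.

If a pants curve is shorter than $\lambda$, we reject. Otherwise we cut each
pair of pants into two right-angled hexagons. By the hexagon formula
\cite[Chap.~2]{Bus}, their sides have length at most
$\Lambda'=C(\Lambda+\log(2/\lambda_1))$.

Place $O(g\Lambda)$ base points on the pants curves, at spacing at most $1$. If
the shortest geodesic has length less than $\lambda$, it crosses a pants curve.
Then, for some base point $p$, a deck transformation of translation length less
than $\lambda$ moves a lift $\tilde p$ by less than $R$.

For each $p$, we list the lifted hexagons that meet the disc of radius $R$
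around $\tilde p$. We use a breadth-first search, starting from a hexagon that
contains $\tilde p$, and detect repetitions with a sorted dictionary. A hexagon
has $O(1)$ neighbours, since the sides along a given pants curve all have the
same length. Each new copy of the initial hexagon gives a deck transformation,
and its trace gives its translation length. We reject if this is less than
$\lambda$.

It remains to bound the search. Suppose that no closed geodesic is shorter than
$\lambda$. By the Margulis lemma, the points of an orbit that lie in a disc of
small fixed radius differ by powers of a single hyperbolic element. So there are
$O(1/\lambda_1)$ of them, and $O(e^R/\lambda_1)$ in a disc of radius $R+1$. The
sides of the hexagons are covered by $O(g\Lambda')$ unit segments. Hence the
search meets at most
\[
N=Cg\Lambda'e^R/\lambda_1
\]
hexagons. We may thus stop and reject as soon as this number is exceeded. If no
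search rejects, we accept.

The test costs $O(g\Lambda N\log N)\le g^{O(1)}\Lambda^3\lambda_1^{-3/2}$. The
conditional moments of $\Lambda$ are polynomial in $g$, by Appendix
\ref{app.lengths}. Also $\EE\lambda_1^{-3/2}=O(1)$, because the density of $x$
is a mixture of powers $x^k$ with $k\ge1$. The average cost is therefore
$g^{O(1)}$.

\section{The constant in the volume asymptotics}\label{app.const}

Let $\rho=W/\Phi$. Then $\rho=K\rho$ and $0\le\rho\le C(1+H)$. We call $\chi$
the \emph{level} of a state, and call a state \emph{pure} if $m=0$ and $n=1$.

A pure state has level $2g-1$, and its $W$ is given by the top coefficient of
the volume polynomial of genus $g$ with one boundary. By \cite{Mir07b}, it
equals $4^{3g-2}(6g-3)!!\int\psi_1^{3g-2}$, and the integral is $1/(24^gg!)$
\cite{Kon}. Since $\Phi_\chi(0)=12^\chi\Gamma(\chi)$, Stirling's formula gives,
at pure states,
\begin{equation}\label{eq.pure}
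\rho=\frac{4^{3g-2}(6g-3)!!}{24^g\,g!\,(2g-2)!\,12^{2g-1}}
\longrightarrow\frac1{4\pi}.
\end{equation}
We show that $\rho$ has the same limit at $\sigma_0=(\chi_0,(1))$, by showing
that most paths from $\sigma_0$ visit a pure state of large level.

Fix a large integer $L$, and let $\chi_0\to\infty$ through odd values. Give to
each path from $\sigma_0$ the product of the masses $k(M)$. Stop it at level
$L$, or earlier at a pure state of level at most $10L$. Let $\mu_t$ be the
resulting measure after $t$ steps, including the stopped paths, and let $\mu$ be
the last of these measures. Then $\rho(\sigma_0)=\mu(\rho)$.

Let $e_t$ be the sum over $t'<t$ of the integrals of $D$ against the part of
$\mu_{t'}$ that is still running. We have $|\mu_t(1)-1|\le e_t$. By
\eqref{eq.lyap}, a step from level $\chi$ multiplies $1+e_t+\mu_t(H)$ by at most
$1+B\chi^{-3/2}$. Therefore
\begin{equation}\label{eq.small}
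e_t+\mu_t(H)=O(L^{-1/2})\qquad\text{for all }t .
\end{equation}

\emph{At level $10L$, most of the mass has $m=0$.} The series
$\Gamma(\chi-\frac23)I^{2/3-\chi}$ gives a second solution of \eqref{eq.rec},
\[
\Psi_\chi(m)=\Gamma(\chi-\tfrac23)\,(4\pi^2)^{\chi-2/3}\,Q_{\chi-2/3}(m-1).
\]
It vanishes exactly at $m=0$. For $m\ge1$ and $\chi\ge3$, it satisfies
\eqref{eq.kappa} with the same proof, now using \eqref{eq.mono} with
$\tau=\chi-\frac53$. Section \ref{sec.upper} used nothing else about $\Phi$, and
we may take $A$ large enough for both solutions.

Hence the sum over the paths from $\sigma_0$ to level $10L$, of their weight
times $\Psi$ at their endpoint, is at most $C\Psi(\sigma_0)$. There are finitely
many states of level $10L$. The mass of those with $m\ge1$ is therefore
$O_L(\Psi(\sigma_0)/\Phi(\sigma_0))$. This is $O_L(\chi_0^{-2/3})$, because
$Q_{\chi_0}(m)\ge Q_{2/3}(1)\,Q_{\chi_0-2/3}(m-1)$.

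\emph{At level $10L$, most of the mass has $n\le7L$.} If $n>7L$, then
$30L\ge s\ge5n-4\nu$ gives $\nu>L$. Hence $H\ge1$, and by \eqref{eq.small} these
states have mass $O(L^{-1/2})$.

\emph{The remaining paths reach a pure state.} From a state with $m=0$ and
$n\ge2$, only the index $j=0$ occurs, and $\kappa_0=1/(s-3)$. The splits have
total mass
\[
\frac1n\sum_i\frac{\max(b_i-3,0)}{s-3}\le\frac1n .
\]
They increase $n$ by $1$. The other moves decrease it by $1$ or $3$, and at
least one such move is available. Rescale the masses of these other moves so as
to obtain a stochastic kernel. This changes $K$ by at most $D$ in total
variation. Replacing the kernel one step at a time, we change the measure on
paths by $O(L^{-1/2})$, by \eqref{eq.small}.

Under the new kernel, $n$ is dominated by the birth-and-death chain that goes up
with probability $1/n$, and down otherwise. The mean passage time of that chain
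from $k$ to $k-1$ is $1+O(1/k)$. Its hitting time of $1$, starting from $n$, is
thus at least $n-1$ and has mean $n+O(\log n)$. By Markov's inequality, it
reaches $1$ from $n\le7L$ within $9L$ steps, with probability $1-O(\log L/L)$.

Altogether, the paths that stop at a pure state have mass
$1+O(L^{-1/2})+O_L(\chi_0^{-2/3})$. The other paths have mass
$O(L^{-1/2})+O_L(\chi_0^{-2/3})$. On the former we use \eqref{eq.pure}, and on
the latter we use $\rho\le C(1+H)$ and \eqref{eq.small}. Letting
$\chi_0\to\infty$ and then $L\to\infty$ gives $\rho(\sigma_0)\to1/4\pi$.

For $\chi_0=2g-1$ we have $W(\sigma_0)=V_{g,1}$. Hence, by \eqref{eq.Phi} and
\eqref{eq.llt},
\[
V_{g,1}\sim\frac1{4\pi}\cdot\frac{(2g-2)!\,(4\pi^2)^{2g-1}}{\sqrt{\pi^3g}}
=\frac{(2g-2)!\,(4\pi^2)^{2g-2}}{\sqrt{\pi g}} .
\]
The constant in \eqref{eq.MZ} does not depend on $n$, so we have proved the
following.

\begin{theorem}\label{th.const}
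For every fixed $n\ge0$, as $g\to\infty$,
\[
V_{g,n}\sim\frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt{\pi g}} .
\]
\end{theorem}

\end{document}
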